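\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\operatorname{\mathbb{P}}}
\newcommand{\E}{\operatorname{\mathbb{E}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Mid}{\mathrm{Mid}}

\begin{document}

\title{Localization of eigenstates in the quantum $p$-spin model}
\author{Claude}
\date{Autonomous unpublished manuscript}
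\maketitle

\begin{abstract}
We prove that for large fixed $p$, the Ising pure $p$-spin model in a transverse field $\Gamma$ has the non-ergodic eigenstate phase predicted by Baldwin, Laumann, Pal and Scardicchio. Given $\Gamma,\eta>0$ and $p$ large enough, every eigenstate whose energy density exceeds $\Gamma+\eta$ in absolute value is exponentially concentrated on a bounded number of Hamming balls of radius $O(N/p)$. All but an exponentially small fraction of them occupy a single ball, up to a global spin flip, and the Schr\"odinger evolution of a typical configuration stays near its starting point for all time. The value $\Gamma$ is the leading-order prediction for the mobility edge at $p=\infty$. In a weak field, typical eigenstates remain localized down to the energy density $(1+o_p(1))\sqrt{(2\log p)/p}$ at which the classical model shatters. The proof combines planting and the soft overlap gap property with a multiscale analysis that uses only boundedly many independent random variables at a time.
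\end{abstract}

\section{Introduction and main results}

Let $p\ge3$ and let $(g_{i_1,\dots,i_p})$ be independent standard Gaussians. The pure $p$-spin Hamiltonian on $\Sigma_N=\{-1,+1\}^N$ is
\[
H_N(\sigma)=\frac{1}{N^{(p-1)/2}}\sum_{1\le i_1,\dots,i_p\le N}g_{i_1,\dots,i_p}\,\sigma_{i_1}\cdots\sigma_{i_p}\,.
\]
We add a transverse field of strength $\Gamma>0$ and study the following operator on $\ell^2(\Sigma_N)$:
\begin{equation}\label{eq:H}
\sH=U+\Gamma A\,,\qquad U=\frac{H_N}{N}\,,\qquad (A\psi)(\sigma)=\frac1N\sum_{i=1}^N\psi(\sigma^{(i)})\,.
\end{equation}
Here $U$ acts by multiplication and $\sigma^{(i)}$ is $\sigma$ with its $i$th spin flipped. In terms of Pauli matrices, $N\sH=H_N(Z_1,\dots,Z_N)+\Gamma\sum_iX_i$, so the eigenvalues of $\sH$ are energy densities. Conjugation by $Z_1\cdots Z_N$ changes the sign of $A$, and $-U$ has the law of $U$, so it is enough to treat positive energies.

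We write $R(\sigma,\sigma')=\langle\sigma,\sigma'\rangle/N$, so that $\E[U(\sigma)U(\sigma')]=R(\sigma,\sigma')^p/N$. Since $\sH$ commutes with the global spin flip when $p$ is even, we measure distances modulo this flip and set
\[
d(\sigma,\sigma')=\frac{1-|R(\sigma,\sigma')|}{2}\,,\qquad B(x,u)=\{\sigma: d(x,\sigma)\le u\}\,,\qquad S_\beta=\{\sigma:U(\sigma)\ge\beta\}\,.
\]
Thus $B(x,u)$ is the union of the Hamming balls of radius $uN$ around $x$ and $-x$.

According to the \emph{eigenstate thermalization hypothesis} (ETH), the expectation of a few-body observable in an eigenstate depends only on the energy. Laumann, Pal and Scardicchio~\cite{LPS14} predicted that ETH fails in the quantum random energy model, which is the case $p=\infty$ of~\eqref{eq:H}. They placed the mobility edge at energy density $|E|=\Gamma$ to leading order; see also~\cite{BLPS16,BFSTV21}. Baldwin, Laumann, Pal and Scardicchio~\cite{BLPS17} then predicted that a non-ergodic phase persists at finite $p$, where the interactions are few-body. In their picture each eigenstate lives in one cluster of the classical landscape, and the phase ends at high temperature where the landscape ceases to be clustered. These predictions rest on the forward-scattering approximation and the replica method.

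\paragraph{Localization beyond the field strength.}
For $p=\infty$, Manai and Warzel~\cite{MW23} proved that the eigenvectors at the edge of the spectrum are localized in the spin glass phase. For finite $p$, Kouraich, Manai and Warzel~\cite{KMW25} proved that the free energy converges to that of the random energy model as $p\to\infty$. We are not aware of a localization theorem at finite $p$. The closest result is due to Yin, Nandkishore and Lucas~\cite{YNL24}, who proved that the low-energy eigenstates of weakly perturbed Hamiltonians built from good LDPC codes are localized. For disordered spin chains, Imbrie's proof of localization~\cite{Imb16} relies on an assumption about level statistics.

Our first theorem is unconditional and does not require the field to be small. Given $c>0$, we say that a unit vector $\psi$ is \emph{concentrated} on $\Lambda\subset\Sigma_N$ if $\|\one_{\Lambda^c}\psi\|\le e^{-cN}$. In all statements $N$ is large enough in terms of the other parameters.

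\begin{theorem}\label{thm:all}
For $\Gamma>0$ and $\eta\in(0,1)$ there exist $C$ and $p_0$, depending only on $(\Gamma,\eta)$, such that for each $p\ge p_0$ there is $c>0$ for which the following holds with probability at least $1-e^{-cN}$. Every normalized eigenvector of $\sH$ with eigenvalue $|E|\ge\Gamma+\eta$ is concentrated on a union of at most $C$ balls of radius $C/p$.
\end{theorem}

Since $\max U$ is close to $\sqrt{2\log2}$ for large $p$, the theorem concerns exponentially many eigenvectors whenever $\Gamma+\eta<\sqrt{2\log 2}$.

\paragraph{Typical eigenstates and absence of transport.}
Theorem~\ref{thm:all} allows an eigenvector to be shared by a few clusters that happen to be in resonance. Such eigenvectors are exponentially rare.

\begin{theorem}\label{thm:typical}
The constants $C$ and $p_0$ can be chosen so that for each $p\ge p_0$ and $\Gamma+\eta\le\beta\le\sqrt{2\log2}-\eta$ there is $c>0$ for which the following hold with probability at least $1-e^{-cN}$.
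\begin{enumerate}
\item Single cluster: in any orthonormal eigenbasis of $\sH$, all but a fraction $e^{-cN}$ of the eigenvectors with eigenvalue at least $\beta$ are concentrated on one ball of radius $C/p$.
\item No escape: all but a fraction $e^{-cN}$ of the configurations $\sigma\in S_\beta$ satisfy
\[
\sup_{t\in\R}\ \sum_{\sigma':\,d(\sigma,\sigma')>C(\log p)/p}\big|\langle\delta_{\sigma'},e^{-it\sH}\delta_\sigma\rangle\big|^2\le \frac CN\,.
\]
\end{enumerate}
\end{theorem}

The second item has no classical analogue. Glauber dynamics is exponentially slow at these energies~\cite{EA24,KW26}, but it does eventually leave its cluster.

\begin{remark}
If $\psi$ is concentrated on $B(x,C/p)$, then the mean square distance between the arrays $(\langle\psi,Z_iZ_j\psi\rangle)_{i,j}$ and $(x_ix_j)_{i,j}$ is $O(1/p)$. In particular the eigenstate Edwards--Anderson parameter $N^{-2}\sum_{i,j}\langle\psi,Z_iZ_j\psi\rangle^2$ equals $1-O(1/p)$. The proof shows that there are $e^{N(\log2-\beta^2/2+o_p(1))}$ eigenvalues above $\beta$, exponentially more than a ball of small fixed radius can accommodate. So there are eigenvectors with exponentially close eigenvalues and macroscopically different two-spin correlations, and ETH fails.
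\end{remark}

\paragraph{The soft overlap gap property and resonances.}
The argument of~\cite{YNL24} has two requirements. Every low-energy configuration must be surrounded by an extensive barrier, and the field must be so weak that tunneling through one barrier is smaller than the many-body level spacing. The first requirement is an overlap gap property, which for large $p$ holds in $S_\beta$ only above $\beta=\sqrt{\log2}$~\cite{GJK23,Kiz23}.

Our starting point is El Alaoui's observation~\cite{EA24} that a \emph{soft} overlap gap property holds at much lower energies. By planting a configuration, one sees that a typical point of $S_\beta$ is surrounded by a barrier, even though some points are not. Let $\beta_c$ be the static critical inverse temperature, which tends to $\sqrt{2\log2}$ as $p\to\infty$~\cite{Tal00}. The soft property holds for $\bar\beta_d<\beta<\beta_c$, where
\[
\bar\beta_d=\inf_{q\in(0,1)}\frac{2\sqrt p\,\varphi\big(\Phi^{-1}(\frac{1+q}{2})\big)}{1-q^p}\le(1+o_p(1))\sqrt{\frac{2\log p}{p}}\,,
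\]
and $\varphi,\Phi$ are the standard normal density and distribution function. It yields localization in this entire range when the field is weak.

\begin{theorem}\label{thm:weak}
Let $p\ge3$ and $\bar\beta_d<\beta<\beta_c$. There exist $\Gamma_0,c>0$ and $u<1/2$ such that for each $\Gamma\in(0,\Gamma_0]$ the following holds with probability at least $1-e^{-cN}$. In any orthonormal eigenbasis of $\sH$, all but a fraction $e^{-cN}$ of the eigenvectors with eigenvalue at least $\beta$ are concentrated on one ball of radius $u$.
\end{theorem}

Most of the work goes into removing the second requirement. In the setting of Theorem~\ref{thm:all}, the tunneling amplitudes between clusters can exceed the level spacing by exponential factors, so resonances have to be controlled at every scale. Standard proofs of Anderson localization~\cite{FS83,AM93} resample the potential in one region while keeping it fixed elsewhere. This is impossible here: $U$ is a polynomial of degree $p$, and its values on one ball determine it everywhere.

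We use planting a second time to get around this. A spike planted on a cluster moves the energy levels of that cluster and barely moves the others, and boundedly many spikes can be varied at once. We write the disorder as a sum of independent copies of exponentially decreasing sizes and reveal them in turn. Each copy detunes most of the remaining clusters, which we then eliminate by a Schur complement. Only a bounded number of scales lie above the level spacing, so this limited independence suffices. The elimination of non-resonant regions scale by scale goes back to Fr\"ohlich and Spencer~\cite{FS83}, and a version with Schur complements appears in the work of Imbrie and Mavi~\cite{IM16}.

We do not determine the nature of the eigenstates throughout the region $|E|<\Gamma$. Section~\ref{sec:para} proves delocalization in part of it, which shows that localized and delocalized states coexist in one spectrum when $1<\Gamma<\sqrt{2\log2}$ and $p$ is large.

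\section{Preliminaries}\label{sec:prelim}

Let $h$ be the binary entropy function with natural logarithms, and let $s(\beta)=\log2-\beta^2/2$. We use the following bounds throughout:
\begin{equation}\label{eq:basic}
|B(x,u)|\le2e^{Nh(u)}\ \ (u\le\tfrac12)\,,\qquad |R(\sigma,\sigma')|^p\le e^{-2p\,d(\sigma,\sigma')}\,,\qquad \E|S_\beta|\le e^{Ns(\beta)}\ \ (\beta>0)\,.
\end{equation}
A union bound gives $\P(\|U\|_\infty>2)\le e^{-N}$. By Bessel's inequality, every orthonormal family $(\psi_i)$ satisfies
\begin{equation}\label{eq:bessel}
\sum_i\|\one_\Lambda\psi_i\|^2\le|\Lambda|\,.
\end{equation}
For an operator $D$, we write $D_{\Lambda\Lambda'}$ for its submatrix with rows in $\Lambda$ and columns in $\Lambda'$, and $D_\Lambda=D_{\Lambda\Lambda}$.

Let $Z_N(\beta)=\sum_\sigma e^{\beta H_N(\sigma)}$. We recall that $N^{-1}\E\log Z_N(\beta)\to\log2+\beta^2/2$ for $\beta<\beta_c$, and that $\beta_c\to\sqrt{2\log2}$ as $p\to\infty$~\cite{Tal00}.

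\begin{lemma}\label{lem:level}
For $0<\beta<\beta_c$ and $t>0$, we have $|S_\beta|\ge e^{N(s(\beta)-t)}$ with probability at least $1-e^{-cN}$, for some $c>0$.
\end{lemma}
\begin{proof}
Take $u>0$ with $\beta_1=\beta+u<\beta_c$. By Gaussian concentration, $Z_N(\beta_1)\ge e^{-u^2N/8}\E Z_N(\beta_1)$ outside an exponentially unlikely event. The terms with $|U-\beta_1|>u$ have expected sum at most $2e^{-u^2N/2}\E Z_N(\beta_1)$, so outside another such event they make up less than half of $Z_N(\beta_1)$. The other terms come from $S_\beta$ and are at most $e^{N\beta_1(\beta_1+u)}$ each. Hence $|S_\beta|\ge\frac12e^{N(s(\beta_1)-\beta_1u-u^2/8)}$, and we take $u$ small.
\end{proof}

The transverse field has little effect on small sets.

\begin{lemma}\label{lem:small}
Fix $u>0$. For large $N$, every set with $|\Lambda|\le e^{uN}$ satisfies $\|A\one_\Lambda\|\le3\sqrt u$.
\end{lemma}
\begin{proof}
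The characters of $\Sigma_N$ diagonalize $A$, and a uniformly chosen eigenvalue is distributed as the average of $N$ random signs. The spectral projection $P$ onto $\{|A|>2\sqrt u\}$ thus has a constant diagonal, which is at most $2e^{-2uN}$ by Hoeffding's inequality. Therefore $\|A\one_\Lambda\|\le2\sqrt u+\|P\one_\Lambda\|_{\rm HS}\le2\sqrt u+(2e^{-uN})^{1/2}$.
\end{proof}

Next we describe the planted decomposition. The \emph{spike} of a probability measure $\nu$ on $\Sigma_N$ is the function $W_\nu(\sigma)=\int R(\sigma,x)^p\,\nu(\rmd x)$. Note that $|W_\nu|\le1$.

\begin{lemma}\label{lem:plant}
Let $V$ have the law of $U$. Let $\nu_1,\dots,\nu_m$ be probability measures such that the matrix $M_{il}=\int W_{\nu_i}\rmd\nu_l$ is invertible. Then
\[
V=\sum_{i=1}^mt_iW_{\nu_i}+\tilde V\,,
\]
where $\tilde V$ is a centered Gaussian field with variances at most $1/N$, and $t\in\R^m$ is independent of $\tilde V$ and has a density bounded by $N^{m/2}$. If $m=1$ and $\nu_1=\delta_x$, then $t_1=V(x)$.
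\end{lemma}
\begin{proof}
The vector $\xi=(\int V\rmd\nu_i)_{i\le m}$ has covariance $M/N$, and $\E[V(\sigma)\xi_i]=W_{\nu_i}(\sigma)/N$. Gaussian regression on $\xi$ gives the decomposition with $t=M^{-1}\xi$. The covariance of $t$ is $M^{-1}/N$, and $\det M\le1$ by Hadamard's inequality.
\end{proof}

Finally we collect some facts about Schur complements. Let $D$ be real symmetric with $D_{\Lambda^c}$ invertible. For $f\in\ell^2(\Lambda)$, let $\Psi_\Lambda(D)f$ be the unique vector that equals $f$ on $\Lambda$ and whose image under $D$ vanishes on $\Lambda^c$. Set
\[
F_\Lambda(D)=D_\Lambda-D_{\Lambda\Lambda^c}D_{\Lambda^c}^{-1}D_{\Lambda^c\Lambda}\,.
\]
Write $\iota$ for extension by zero. Then $D\Psi_\Lambda(D)=\iota F_\Lambda(D)$ and $\Psi_\Lambda(D)^{\sf T}\iota=I$. If $D'$ is a second such operator, it follows that
\begin{equation}\label{eq:diff}
F_\Lambda(D)-F_\Lambda(D')=\Psi_\Lambda(D)^{\sf T}(D-D')\Psi_\Lambda(D')\,.
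\end{equation}
Schur complements can be taken in stages. Suppose $\Lambda=\Lambda'\sqcup\Xi$, $F=F_\Lambda(D)$ and $F_\Xi$ is invertible. Then $D_{(\Lambda')^c}$ is invertible and
\begin{equation}\label{eq:stages}
F_{\Lambda'}(D)=F_{\Lambda'}-F_{\Lambda'\Xi}F_\Xi^{-1}F_{\Xi\Lambda'}\,,\qquad
\Psi_{\Lambda'}(D)f=\Psi_\Lambda(D)\big(f-F_\Xi^{-1}F_{\Xi\Lambda'}f\big)\,.
\end{equation}

\section{Local landscape around the high points}\label{sec:local}

In this section and the next two, $\Gamma$ and $\eta$ are fixed. We set
\[
a=\frac\eta8\,,\qquad k=\Big\lceil\frac{16}{a^2}\Big\rceil\,,\qquad\gamma=\frac{\Gamma}{\Gamma+2a}<1\,,
\]
and choose $\rho>0$ with $2k\rho<1/2$ and $h(2k\rho)\le1/k$. These constants do not depend on $p$. The quantities
\[
r=\frac{\log k}{2p}\,,\qquad\omega=2h(r)\,,\qquad\theta=\frac{3\Gamma\sqrt\omega}{a}
\]
tend to zero as $p\to\infty$, and we assume $r<\rho$ and $\theta\le1$. By~\eqref{eq:basic}, $|R|^p\le1/k$ at distances $d\ge r$.

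Let $U_0$ be a copy of $U$ multiplied by a deterministic constant in $(0,1]$, and let $L=\{U_0\ge a\}$. Join two points of $L$ when their distance is at most $\rho$, and call the connected components \emph{wells}. Treating the large values of the potential separately from the rest follows~\cite{MW23,KMW25}, and a bound on the diameter of such components also appears in~\cite{KMW25}.

\begin{lemma}\label{lem:wells}
On an event $\Omega_0$ of probability at least $1-e^{-N/4}$, we have $\|U_0\|_\infty\le2$ and every well $\cC$ has the following properties.
\begin{enumerate}
\item It has diameter at most $2k\rho$ and is covered by fewer than $k$ balls of radius $r$. In particular $|\cC|\le n:=2ke^{Nh(r)}$.
\item It carries a probability measure $\nu_\cC$ with $W_{\nu_\cC}\ge2/k$ on $\cC$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a tuple $(x_1,\dots,x_k)$, with repetitions allowed, let $Q=k^{-2}\sum_{i,l}R(x_i,x_l)^p$. The average of $U_0$ over the tuple has variance at most $Q/N$. If $Q\le4/k\le a^2/4$, the tuple therefore lies in $L$ with probability at most $e^{-2N}$. At most $2^N(2e^{N/k})^k$ tuples lie in a ball of radius $2k\rho$. So with the stated probability, $\|U_0\|_\infty\le2$ and
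\begin{equation}\label{eq:Q}
Q>4/k\quad\text{for every $k$-tuple of points of $L$ contained in a ball of radius $2k\rho$.}
\end{equation}
A tuple with pairwise distances larger than $r$ has $Q\le2/k$. Hence no ball of radius $2k\rho$ contains $k$ such points of $L$.

Suppose that a well contains $x$ and a point outside $B(x,2k\rho)$. Along a chain joining them, $d(x,\cdot)$ takes a value in each interval $[2i\rho,(2i+1)\rho]$ with $0\le i<k$. This gives $k$ points of $L\cap B(x,2k\rho)$ at pairwise distances at least $\rho>r$, a contradiction. A maximal subset of the well with pairwise distances larger than $r$ now provides the cover.

For the second item, let $\nu_\cC$ minimize $\int W_\nu\rmd\nu\ge0$ among probability measures on $\cC$, and let $Q_*$ be the minimum. A tuple of independent samples from $\nu_\cC$ has $\E Q\le Q_*+1/k$, so $Q_*\ge3/k$ by~\eqref{eq:Q}. Differentiating at the minimum in the direction $\delta_\sigma-\nu_\cC$ gives $W_{\nu_\cC}(\sigma)\ge Q_*$ for every $\sigma\in\cC$.
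\end{proof}

Call a well \emph{regular} if it is contained in one ball of radius $r$, and \emph{irregular} otherwise. The next lemma is the form of the soft overlap gap property that we need.

\begin{lemma}\label{lem:soft}
For $u>0$, the expectation on $\Omega_0$ of the number of irregular wells that meet $\{U_0\ge u\}$ is at most $2e^{N(s(u)-a^2/16)}$.
\end{lemma}
\begin{proof}
Such a well contains a point $x$ with $u\le U_0(x)\le2$ and a point $y$ with $r<d(x,y)\le2k\rho$. Planting at $x$ gives $U_0(y)=R(x,y)^pU_0(x)+\tilde U(y)$, with $\tilde U$ independent of $U_0(x)$. The first term is at most $2/k\le a/2$. So $y\in L$ forces $\tilde U(y)\ge a/2$, which has probability at most $e^{-Na^2/8}$. There are at most $2e^{N/k}\le2e^{Na^2/16}$ choices of $y$, and we sum over $x$.
\end{proof}

We now eliminate the complement of $L$. This is the step that requires the energy to exceed $\Gamma$. Let $G=\sum_{m\ge1}\gamma^mA^m$. Since $A$ is stochastic and flips one spin at a time,
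\begin{equation}\label{eq:Gtail}
\sum_{y:\,d(x,y)>u}G(x,y)\le\frac{\gamma^{uN}}{1-\gamma}\,.
\end{equation}

\begin{lemma}\label{lem:tunnel}
Assume $\Omega_0$. Let $D=U_0+v+\Gamma A-E$, where $E\ge\Gamma+4a$ and $v$ is a real function with $\|v\|_\infty\le a$. Then $D_{L^c}$ is invertible and the following hold.
\begin{enumerate}
\item $\|\Psi_L(D)-\iota\|\le\theta/2$ and $\|F_L(D)-(U_0+v-E)_L\|\le\theta/4$.
\item $|F_L(D)(x,y)|\le(\Gamma+2a)G(x,y)$ for distinct $x,y\in L$.
\item For $f\in\ell^2(L)$ and $u>0$, the part of $\Psi_L(D)f$ at distance more than $u$ from the support of $f$ has norm at most $\gamma^{uN}\|f\|/(1-\gamma)$.
\end{enumerate}
\end{lemma}
\begin{proof}
On $L^c$ we have $E-U_0-v\ge\Gamma+2a$. A Neumann series in $\Gamma A$ gives $\|D_{L^c}^{-1}\|\le1/(2a)$. It also bounds the entries of $D_{L^c}^{-1}$ in absolute value by those of $(\Gamma+2a)^{-1}\sum_{m\ge0}\gamma^mA^m$. This proves the second item, and shows that $|\Psi_L(D)f|\le G|f|$ on $L^c$. At distance more than $u$ from the support of $f$, only the terms $m>uN$ of $G$ contribute, which gives the third item.

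Distinct wells have no common neighbor in the hypercube, so the operators $A\one_\cC$ have orthogonal ranges. Since $n\le e^{\omega N}$, Lemma~\ref{lem:small} gives $\Gamma\|A\one_L\|\le3\Gamma\sqrt\omega=a\theta$. Hence $\|\Psi_L(D)-\iota\|\le\theta/2$. The second norm in the first item is at most $a\theta+a\theta^2/2\le\theta/4$.
\end{proof}

\section{Proof of Theorem~\ref{thm:all}: Elimination of the non-resonant wells}\label{sec:elim}

We introduce a second group of constants, again independent of $p$:
\[
\delta=\frac\rho6\log\frac1\gamma\,,\qquad J=\Big\lceil\frac3\delta\Big\rceil\,,\qquad\zeta=\frac{\delta}{3J}\,,\qquad K=1+\Big\lceil\frac{J\delta+2}{\zeta}\Big\rceil\,,
\]
\[
w=\frac{1}{kK^J}\,,\qquad b=\frac1{10}\min\Big\{\zeta,\frac{a^2}{16}\Big\}\,.
\]
We take $p$ large enough that $r<\rho$ and
\begin{equation}\label{eq:plarge}
K\big(e^{-2p\rho}+3\theta\big)\le\frac w2\,,\qquad(J+1)\omega+2\theta\le b\,,\qquad\beta_c>\sqrt{2\log2}-\frac\eta2\,.
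\end{equation}
For $0\le j\le J$ let
\[
\lambda_j=\frac1Ne^{-j\delta N}\,,\qquad\kappa_j=e^{(3j\zeta-5\delta)N}\le e^{-4\delta N}\,.
\]
Let $V_0,\dots,V_{J-1}$ be independent copies of $U$, and let $U_0$ be one more independent copy multiplied by $(1-\sum_{j<J}\lambda_j^2)^{1/2}$. Put $U_{j+1}=U_j+\lambda_jV_j$. Then $U_J$ has the law of $U$, and from now on $U=U_J$. Let $\cF_j$ be the $\sigma$-field generated by $U_0,V_0,\dots,V_{j-1}$. The wells are those of $U_0$.

Fix an energy $E\ge\Gamma+4a$. Call an operator \emph{$j$-admissible} if it has the form
\[
D=U_j+v+\Gamma A-E\,,\qquad v\text{ a real function with }\|v\|_\infty\le3\lambda_j\,.
\]
If $\|V_j\|_\infty\le2$, then every $(j+1)$-admissible operator is $j$-admissible. Lemma~\ref{lem:tunnel} applies to every $0$-admissible operator.

We construct an $\cF_j$-measurable family $\cB_j$ of disjoint \emph{blocks}, each a union of at most $K^j$ wells. Its union is denoted by $\Lambda_j$. We also construct an $\cF_j$-measurable symmetric nonnegative matrix $\tau_j$, indexed by $\cB_j$ and with zero diagonal. For every $j$-admissible $D$, they will satisfy:
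\begin{itemize}
\item[(A)] $D_{\Lambda_j^c}$ is invertible, and $\|\Psi_{\Lambda_j}(D)f-\Psi_L(D)f\|\le je^{-2\delta N}\|f\|$ for $f\in\ell^2(\Lambda_j)$.
\item[(B)] $\|F_{\Lambda_j}(D)_{XY}\|\le\tau_j(X,Y)$ for distinct $X,Y\in\cB_j$.
\item[(C)] $\sum_Y\tau_j(X,Y)\le\kappa_j\lambda_j$ for every $X\in\cB_j$.
\end{itemize}
The construction may \emph{abort}. In that case the current family and all later ones are declared empty, and (A)--(C) are not asserted. It aborts at the start if $\Omega_0$ fails, and on the way from $j$ to $j+1$ if $\|V_j\|_\infty>2$ or if one of two events described below occurs. By (A) and Lemma~\ref{lem:tunnel},
\begin{equation}\label{eq:Psi}
\|\Psi_{\Lambda_j}(D)-\iota\|\le\theta\,,\qquad\|\Psi_{\Lambda_j}(D)\|\le2\,.
\end{equation}

To begin, let $\cB_0$ be the family of all wells, and for distinct wells let
\[
\tau_0(\cC,\cC')=(\Gamma+2a)\sum_{x\in\cC,\,y\in\cC'}G(x,y)\,.
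\]
Lemma~\ref{lem:tunnel} gives (A) and (B). By~\eqref{eq:Gtail}, the row sums of $\tau_0$ are at most $(\Gamma+2a)ne^{-6\delta N}/(1-\gamma)$. This gives (C), because $h(r)<\delta$.

Now suppose that the construction has reached stage $j<J$. Say that $X\in\cB_j$ \emph{survives} if $\|V_j\|_\infty\le2$ and the matrix $F_{\Lambda_j}(U_{j+1}+\Gamma A-E)_{XX}$ has an eigenvalue in $[-13\lambda_{j+1},13\lambda_{j+1}]$. The next lemma is a Wegner estimate~\cite{Weg81} for several blocks at once.

\begin{lemma}\label{lem:wegner}
Let $\pi=e^{(\omega-\delta)N}$. For $m\le K$ and distinct blocks $X_1,\dots,X_m\in\cB_j$,
\[
\P\big(X_1,\dots,X_m\text{ all survive}\,\big|\,\cF_j\big)\le\pi^m\,.
\]
\end{lemma}
\begin{proof}
Let $\nu_i$ be the average of the measures $\nu_\cC$ over the wells in $X_i$, and let $W_i=W_{\nu_i}$. Distinct wells are more than $\rho$ apart, so Lemma~\ref{lem:wells} and~\eqref{eq:plarge} give
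\[
W_i\ge2w-e^{-2p\rho}\ge w\ \text{ on }X_i\,,\qquad|W_i|\le e^{-2p\rho}\ \text{ on }X_l\text{ for }l\ne i\,.
\]
The matrix $M$ of Lemma~\ref{lem:plant} is thus strictly diagonally dominant, and we can write $V_j=\sum_it_iW_i+\tilde V$. Condition on $\tilde V$ as well, and let $T\subset\R^m$ be the set of $t$ for which $\|V_j\|_\infty\le2$. For $t\in T$, let $F_i(t)$ be the matrix that decides the survival of $X_i$.

Take $t,t'\in T$ and an index $i$ with $|t_i-t_i'|=\|t-t'\|_\infty$. We may assume $t_i\ge t_i'$. By~\eqref{eq:diff} and~\eqref{eq:Psi}, the symmetric matrix $\lambda_j^{-1}(F_i(t)-F_i(t'))$ differs from multiplication by $(t_i-t_i')W_i$ on $X_i$ by at most
\[
m\big(e^{-2p\rho}+3\theta\big)\|t-t'\|_\infty\le\frac w2\|t-t'\|_\infty
\]
in norm. Therefore, in the sense of quadratic forms,
\begin{equation}\label{eq:mono}
F_i(t)-F_i(t')\succeq\frac{w\lambda_j}{2}\|t-t'\|_\infty\,I\,.
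\end{equation}

List the eigenvalues of each $F_i(t)$ in increasing order, and fix one position in each list. There are at most $(K^Jn)^m$ such choices. Consider the set of $t\in T$ for which all $m$ chosen eigenvalues lie in $[-13\lambda_{j+1},13\lambda_{j+1}]$. By~\eqref{eq:mono} and the min-max principle, its $\ell^\infty$-diameter is at most $52e^{-\delta N}/w$. The density of $t$ is at most $N^{m/2}$, so the probability in the statement is at most
\[
\big(52\,w^{-1}K^Jn\sqrt N\,e^{-\delta N}\big)^m\le\pi^m\,.\qedhere
\]
\end{proof}

\paragraph{Removing the blocks that do not survive.}
Assume $\|V_j\|_\infty\le2$. Let $\Lambda_{j+1}$ be the union of the survivors, and let $\Xi=\Lambda_j\setminus\Lambda_{j+1}$. Let $D$ be $(j+1)$-admissible and put $F=F_{\Lambda_j}(D)$. By~\eqref{eq:diff} and~\eqref{eq:Psi}, $F$ is within $12\lambda_{j+1}$ of the matrix used to define survival. Hence $\|F_{XX}^{-1}\|\le1/\lambda_{j+1}$ for every block $X\subset\Xi$.

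By (B), (C) and Schur's test, the part of $F$ outside its diagonal blocks has norm at most $\kappa_j\lambda_j\le e^{-3\delta N}\lambda_{j+1}$. So $F_\Xi$ can be inverted by a Neumann series around its diagonal blocks, and $\|F_\Xi^{-1}F_{\Xi\Lambda_{j+1}}\|\le2e^{-3\delta N}$. Together with~\eqref{eq:stages} and~\eqref{eq:Psi}, this proves (A) at stage $j+1$.

Inserting the same series in~\eqref{eq:stages} gives, for distinct survivors $X$ and $Y$,
\begin{equation}\label{eq:tauhat}
\|F_{\Lambda_{j+1}}(D)_{XY}\|\le\hat\tau(X,Y)\,,\qquad\text{where}\quad\hat\tau=\sum_{q\ge0}\lambda_{j+1}^{-q}\,\tau_j^{\,q+1}\,.
\end{equation}
The matrix $\hat\tau$ is symmetric, with row sums at most $2\kappa_j\lambda_j$. Its definition sums over all intermediate blocks, surviving or not, so it is $\cF_j$-measurable.

\paragraph{Merging the strongly coupled survivors.}
Let $\vartheta=\kappa_j\lambda_{j+1}e^{2\zeta N}$. Call a pair of distinct blocks of $\cB_j$ \emph{strong} if $\hat\tau(X,Y)>\vartheta$, and \emph{weak} otherwise. The row sums of $\hat\tau/\vartheta$ are at most $\Delta:=2e^{(\delta-2\zeta)N}$, so each block belongs to at most $\Delta$ strong pairs. Since $\omega<\zeta$,
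\begin{equation}\label{eq:subcritical}
\Delta\pi\le e^{-\zeta N}\,.
\end{equation}
We abort if either of the following events occurs.
\begin{enumerate}
\item Some $K$ survivors form a connected set in the graph of strong pairs.
\item For some $X\in\cB_j$, the sum of $\hat\tau(X,Y)/\vartheta$ over the survivors $Y$ that form a weak pair with $X$ exceeds $K$.
\end{enumerate}
There are at most $2^N(K-1)!\,\Delta^{K-1}$ connected sets of $K$ blocks. By Lemma~\ref{lem:wegner} and~\eqref{eq:subcritical}, the first event has conditional probability at most $2^N(K-1)!\,e^{-(K-1)\zeta N}$.

In the second event every summand is at most $1$. So if the sum exceeds $K$, then the sum of $\prod_i\hat\tau(X,Y_i)/\vartheta$ over ordered $K$-tuples of distinct such survivors is at least $K!\ge1$. The conditional mean of this last sum is at most $(\Delta\pi)^K$. The second event therefore has conditional probability at most $2^Ne^{-K\zeta N}$.

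If neither event occurs, the blocks of $\cB_{j+1}$ are the unions of the connected components of the survivors in the graph of strong pairs. Each consists of fewer than $K$ blocks of $\cB_j$. For distinct $X',Y'\in\cB_{j+1}$, let $\tau_{j+1}(X',Y')$ be the sum of $\hat\tau(X,Y)$ over the old blocks $X\subset X'$ and $Y\subset Y'$. Property (B) follows from~\eqref{eq:tauhat}. Only weak pairs contribute to $\tau_{j+1}$, so its row sums are at most $K^2\vartheta\le\kappa_{j+1}\lambda_{j+1}$. This is (C), and the induction is complete.

\paragraph{From blocks to eigenvectors.}
We run the construction, with the same fields $U_0,V_0,\dots,V_{J-1}$, for every energy in the grid
\[
\cE=\{\Gamma+4a+i\lambda_J:i\ge0\}\cap[\Gamma+4a,\Gamma+2]\,,\qquad|\cE|\le3Ne^{J\delta N}\,.
\]
Since $(K-1)\zeta\ge J\delta+2$, the probability that one of the two events above occurs at some energy and some stage is at most $e^{-N}$.

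Each pair of distinct blocks of $\cB_{j+1}$ contains its own pair of survivors from $\cB_j$. By Lemma~\ref{lem:wegner}, the expected number of pairs of blocks in $\cB_J$ is thus at most $4^N\pi^{2J}$. Since $J\delta\ge3$ and $J\omega\le b$,
\[
|\cE|\,4^N\pi^{2J}\le3Ne^{N(\log4-J\delta+2J\omega)}\le e^{-N}\,.
\]
Let $\Omega$ be the event that $\|U\|_\infty\le2$ and that, for every $E\in\cE$, the construction does not abort and $|\cB_J|\le1$. We have shown that $\P(\Omega)\ge1-e^{-N/5}$.

Assume $\Omega$, and let $\psi$ be a normalized eigenvector with eigenvalue $E'\ge\Gamma+4a$. Since $E'\le\Gamma+2$, there is a unique $E\in\cE$ with $E\le E'<E+\lambda_J$. The operator $D=\sH-E'$ is $J$-admissible at this energy, and $D\psi=0$. By (A), $\psi=\Psi_{\Lambda_J}(D)f$, where $f$ is the restriction of $\psi$ to $\Lambda_J$. In particular $\Lambda_J$ is nonempty, so it is a single block, which we denote by $X(\psi)$.

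Recall that $\Psi_L(D)f$ agrees with $f$ on $L$. From~\eqref{eq:Psi}, (A) and Lemma~\ref{lem:tunnel} we obtain
\begin{equation}\label{eq:core}
\|\one_{X(\psi)}\psi\|\ge\frac12\,,\qquad\|\one_{L\setminus X(\psi)}\psi\|\le Je^{-2\delta N}\,,
\end{equation}
and, for every $u>0$,
\begin{equation}\label{eq:decay}
\big\|\one_{\{d(\cdot,X(\psi))>u\}}\psi\big\|\le\frac{\gamma^{uN}}{1-\gamma}+Je^{-2\delta N}\,.
\end{equation}
The block $X(\psi)$ is covered by at most $kK^J$ balls of radius $r$. Taking $u=r$ in~\eqref{eq:decay} shows that $\psi$ is concentrated on the concentric balls of radius $2r=(\log k)/p$. This proves Theorem~\ref{thm:all}.\qed

\section{Proof of Theorem~\ref{thm:typical}: Counting the exceptional eigenstates}\label{sec:count}

Call a block \emph{regular} if it consists of one regular well. On $\Omega$, call an eigenvector $\psi$ with eigenvalue at least $\Gamma+4a$ regular if $X(\psi)$ is regular. By~\eqref{eq:decay}, a regular eigenvector is concentrated on one ball of radius $2r$. In an orthonormal eigenbasis, let $\cN(\beta)$ be the number of eigenvectors with eigenvalue at least $\beta$, and let $\cN^*(\beta)$ be the number of those that are not regular. Neither number depends on the basis, since $X(\psi)$ depends only on the eigenvalue.

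\begin{lemma}\label{lem:count}
For $\Gamma+4a\le\beta\le2$, outside an exponentially unlikely event,
\[
\cN(\beta)\le e^{N(s(\beta)+2b)}\,,\qquad\cN^*(\beta)\le e^{N(s(\beta)-8b)}\,.
\]
\end{lemma}
\begin{proof}
Fix $E\in\cE$ with $E\ge\beta-\lambda_J$. By the first item of Lemma~\ref{lem:tunnel}, a well can survive the first stage only if it meets $\{U_0\ge\beta-\theta\}$. Let $m_0$ be the number of wells of $\cB_0$ with this property, and let $m_0^*$ count the irregular ones among them. For $j\ge1$, let $m_j=|\cB_j|$ and let $m_j^*$ count the blocks of $\cB_j$ that are not regular. Since $s(\beta-\theta)\le s(\beta)+2\theta$, Eq.~\eqref{eq:basic} and Lemma~\ref{lem:soft} give
\[
\E m_0\le e^{N(s(\beta)+2\theta)}\,,\qquad\E m_0^*\le2e^{N(s(\beta)+2\theta-a^2/16)}\,.
\]
A non-regular block of $\cB_{j+1}$ either is a non-regular survivor from $\cB_j$ or contains a strong pair of survivors. By Lemma~\ref{lem:wegner} and~\eqref{eq:subcritical},
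\[
\E m_{j+1}\le\pi\E m_j\,,\qquad\E m_{j+1}^*\le\pi\E m_j^*+\Delta\pi^2\E m_j\le\pi\big(\E m_j^*+e^{-\zeta N}\E m_j\big)\,.
\]
Iterating, we find
\[
\E m_J\le\pi^Je^{N(s(\beta)+2\theta)}\,,\qquad\E m_J^*\le(J+2)\,\pi^Je^{N(s(\beta)+2\theta-10b)}\,.
\]

On $\Omega$, Eqs.~\eqref{eq:core} and~\eqref{eq:bessel} show that at most $4K^Jn\,m_J$ eigenvalues lie in $[E,E+\lambda_J)$. At most $4K^Jn\,m_J^*$ of them have a non-regular eigenvector. We sum over the grid and use $4K^Jn|\cE|\pi^J\le e^{(J+1)\omega N}$ together with~\eqref{eq:plarge}, to get
\[
\E[\cN(\beta)\one_\Omega]\le e^{N(s(\beta)+b)}\,,\qquad\E[\cN^*(\beta)\one_\Omega]\le(J+2)e^{N(s(\beta)-9b)}\,.
\]
Markov's inequality finishes the proof.
\end{proof}

Now let $\beta$ be as in Theorem~\ref{thm:typical}. We work on $\Omega$, and on the events of Lemmas~\ref{lem:level} and~\ref{lem:count} at the finitely many levels used below. Since $\|U-U_0\|_\infty\le a$, we have $S_\beta\subset L$. We verify the two items in turn.

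\begin{enumerate}
\item Single cluster: we saw in Lemma~\ref{lem:tunnel} that $\Gamma\|A\one_L\|\le\theta$. The quadratic form of $\sH$ is therefore at least $\beta$ on the unit sphere of $\ell^2(S_{\beta+\theta})$. As $\beta+\theta<\beta_c$, the min-max principle and Lemma~\ref{lem:level} give
\[
\cN(\beta)\ge|S_{\beta+\theta}|\ge e^{N(s(\beta)-2b)}\,.
\]
Hence $\cN^*(\beta)/\cN(\beta)\le e^{-6bN}$.

\item No escape: let $\beta'=\beta-b$, so that $\beta'\ge\Gamma+4a$ and $s(\beta')\le s(\beta)+2b$. For $\sigma\in S_\beta$, expand $\delta_\sigma$ in the eigenbasis and split it as $f_1+f_2+f_3$. The part $f_1$ involves the eigenvalues below $\beta'$. Among the other eigenvectors, $f_2$ involves the regular ones with $\sigma\in X(\psi)$, and $f_3$ involves the rest.

For the first part, $\|(\sH-U(\sigma))\delta_\sigma\|=\Gamma/\sqrt N$ implies $\|f_1\|\le\Gamma/(b\sqrt N)$.

For the third part, Eq.~\eqref{eq:core} and Lemmas~\ref{lem:count} and~\ref{lem:level} give
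\[
\sum_{\sigma\in S_\beta}\|f_3\|^2\le\cN^*(\beta')+J^2e^{-4\delta N}\cN(\beta')\le2e^{N(s(\beta)-6b)}\le2e^{-5bN}|S_\beta|\,,
\]
where we used $\delta\ge30b$. So $\|f_3\|\le e^{-bN}$ for all but a fraction $2e^{-3bN}$ of $S_\beta$.

For every eigenvector involved in $f_2$, the block $X(\psi)$ is the well containing $\sigma$, and this well lies in $B(\sigma,2r)$. There are at most $4n$ such eigenvectors, by~\eqref{eq:core} and~\eqref{eq:bessel}. Apply~\eqref{eq:decay} to each of them with $u=h(r)/\log(1/\gamma)$. By the Cauchy--Schwarz inequality, uniformly in $t$,
\[
\big\|\one_{B(\sigma,2r+u)^c}\,e^{-it\sH}f_2\big\|\le2\sqrt n\Big(\frac{e^{-Nh(r)}}{1-\gamma}+Je^{-2\delta N}\Big)\,.
\]
The right-hand side is exponentially small, and $2r+u\le C(\log p)/p$. The evolution preserves the norms of $f_1$ and $f_3$, so adding the three bounds proves the claim.\qed
\end{enumerate}

\section{The weak field case}\label{sec:weak}

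Here we prove Theorem~\ref{thm:weak}. We follow the mechanism of~\cite{YNL24}, with the soft overlap gap property replacing their barriers and the planted spike replacing their random longitudinal field. Let $\mu_\beta(\sigma)=e^{\beta H_N(\sigma)}/Z_N(\beta)$. By~\cite[Theorem 3.1]{EA24}, for $\bar\beta_d<\beta<\beta_c$ there exist $\eps,c_0>0$ and $0<q_0<q_3<1$ such that
\begin{equation}\label{eq:softEA}
\E\mu_\beta\big(\{x:\exists\,y\in S_{(1-\eps)\beta}\text{ with }q_0\le R(x,y)\le q_3\}\big)\le e^{-c_0N}\,.
\end{equation}
Call $x$ \emph{gapped} if it does not belong to the set in~\eqref{eq:softEA}. For such $x$ we have $U(y)<(1-\eps)\beta$ whenever $q_0^p\le R(x,y)^p\le q_3^p$, using $U(-y)=U(y)$ when $p$ is even. Let $q_1<q_2$ divide $[q_0,q_3]$ into three equal parts. For any $x$ put
\[
\In=\{R(x,\cdot)^p\ge q_2^p\}\,,\qquad\Out=\{R(x,\cdot)^p\le q_1^p\}\,,\qquad\Mid=\Sigma_N\setminus(\In\cup\Out)\,.
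\]

We first separate the spectra of $\sH_\In$ and $\sH_\Out$. Write $U=tR(x,\cdot)^p+\tilde U$ as in Lemma~\ref{lem:plant}. As $t$ increases, each ordered eigenvalue of $\sH_\In$ grows at rate at least $q_2^p$, and each ordered eigenvalue of $\sH_\Out$ grows at rate at most $q_1^p$. A given pair is therefore within $e^{-3N}$ with probability $O(\sqrt Ne^{-3N})$. There are at most $8^N$ choices of $x$ and of the pair. So outside an exponentially unlikely event, the two spectra are at least $e^{-3N}$ apart for every $x$.

Now let $x$ be gapped, and let $\psi$ be a normalized eigenvector with eigenvalue $E\ge\beta$. Put $m=\lfloor(q_1-q_0)N/2\rfloor$. At every point within Hamming distance $m$ of $\Mid$, the eigenvalue equation gives $|\psi|\le\frac{\Gamma}{\eps\beta}A|\psi|$. Iterating,
\[
\|\one_\Mid\psi\|\le\Big(\frac{\Gamma}{\eps\beta}\Big)^m\le e^{-5N}
\]
if $\Gamma_0\le1$ is small enough. The sets $\In$ and $\Out$ are not adjacent, so $\|(\sH_\In-E)\one_\In\psi\|\le e^{-5N}$, and likewise for $\Out$. Since $E$ is at least $e^{-3N}/2$ away from one of the two spectra,
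\[
\min\big\{\|\one_\In\psi\|,\|\one_\Out\psi\|\big\}\le2e^{-2N}\,.
\]

Let $u=(1-q_0)/2$, so that $B(x,u)^c\subset\Out$. We have shown that either $\psi$ is concentrated on a ball of radius $u$, or $|\psi(x)|\le2e^{-2N}$ at every gapped $x$. It remains to count the eigenvectors of the second kind.

Since $\|(U-E)\psi\|\le\Gamma$, the mass of $\psi$ outside $S_{\beta-2\Gamma}$ is at most $1/4$. An eigenvector of the second kind thus has mass at least $1/2$ on the set $Y$ of non-gapped points of $S_{\beta-2\Gamma}$. By~\eqref{eq:bessel}, there are at most $2|Y|$ of them. Markov's inequality, applied to $Z_N(\beta)$ and to~\eqref{eq:softEA}, shows that outside an exponentially unlikely event
\[
|Y|\le e^{-N\beta(\beta-2\Gamma)}Z_N(\beta)\,\mu_\beta(Y)\le e^{N(s(\beta)+2\beta\Gamma_0-c_0/2)}\,.
\]
On the other hand, by the min-max principle and Lemma~\ref{lem:level}, the number of eigenvalues that are at least $\beta$ is no less than $|S_{\beta+\Gamma_0}|\ge e^{N(s(\beta+\Gamma_0)-c_0/8)}$. For small $\Gamma_0$, the ratio of the two counts is at most $e^{-c_0N/4}$.\qed

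\section{The paramagnetic case}\label{sec:para}

We end with a complementary statement below the field strength. It covers the region where the entropy of the transverse field exceeds that of the classical Hamiltonian, which is the quantum paramagnet identified by Goldschmidt~\cite{Gol90}.

\begin{proposition}\label{prop:para}
Let $0<\beta<\Gamma$ satisfy $h\big(\frac{1-\beta/\Gamma}{2}\big)>s(\beta)$. For every $\eps>0$ there is $c=c(\beta,\Gamma,\eps)>0$ such that, for every $p\ge3$, the following holds with probability tending to one. In any orthonormal eigenbasis of $\sH$, all but a fraction $e^{-cN}$ of the eigenvectors $\psi$ with eigenvalue at least $\beta$ satisfy $\|\one_\Lambda\psi\|\le\eps$ for all sets $\Lambda$ with $|\Lambda|\le e^{cN}$.
\end{proposition}
\begin{proof}
Let $P$ be the spectral projection of $\Gamma A$ onto $[\beta+t,\infty)$, and let $m$ be its rank. If $t\in(0,\beta)$ is small enough, then $m\ge e^{N(s(\beta-t)+3t)}$ by Stirling's formula. We have $\E\operatorname{tr}(PUP)^2\le\E\operatorname{tr}(U^2P)=m/N$. So with probability tending to one, $PUP$ has at most $m/2$ eigenvalues below $-t$. By the min-max principle, $\sH$ then has at least $m/2$ eigenvalues in $[\beta,\infty)$.

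With probability tending to one we also have $|S_{\beta-t}|\le e^{N(s(\beta-t)+t)}$. By~\eqref{eq:bessel}, all but a fraction $2e^{-tN}$ of these eigenvectors then have mass at most $e^{-tN}$ on $S_{\beta-t}$. For any of them, with eigenvalue $E$, Lemma~\ref{lem:small} gives
\[
t\,\|\one_{\Lambda\setminus S_{\beta-t}}\psi\|\le\|\one_\Lambda(E-U)\psi\|=\Gamma\|\one_\Lambda A\psi\|\le3\Gamma\sqrt c\,.
\]
It remains to take $c$ small.
\end{proof}

The sets in Theorem~\ref{thm:all} have $e^{O(N(\log p)/p)}$ elements, so for large $p$ the conclusions of that theorem and of Proposition~\ref{prop:para} exclude each other. The function $m\mapsto m^{-2}\big(\log2-h(\frac{1-m}{2})\big)$ increases strictly from $1/2$ to $\log2$ on $(0,1)$. Hence the hypothesis of the proposition holds for small $\beta$ whenever $\Gamma>1$, and for $1<\Gamma<\sqrt{2\log2}$ both kinds of eigenstates occur in the same spectrum.

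Moreover, for any fixed $m<1$, the hypothesis holds at $\beta=m\Gamma$ once $\Gamma$ is close enough to $\sqrt{2\log2}$. So the threshold $\Gamma$ in Theorem~\ref{thm:all} cannot be replaced by $m\Gamma$ for all field strengths. For $\Gamma\le1$ the proposition gives no information, and it remains open to prove that delocalization sets in near $|E|=\Gamma$.

\end{document}
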